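\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{Theo}{Theorem}
\newtheorem{Lem}{Lemma}
\newcommand{\B}{\mathcal{B}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}
\title[Bochner-Riesz means in the ball]{The Bochner-Riesz means for Fourier-Bessel expansions in the ball of any dimension: critical index, maximal operator and divergence}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the Bochner-Riesz means of the Dirichlet eigenfunction expansion in the unit ball of $\R^n$, $n\ge3$, for functions that need not be radial. With $\kappa=|1/p-1/2|$, we prove that the critical index in $L^p$ is $\kappa/2$ for $\kappa\le 1/(2n)$ and $n\kappa-1/2$ for $\kappa\ge1/(2n-2)$. In the remaining interval our bounds differ by at most $1/(8n-4)$. The same results hold for the maximal operator when $p\ge2$. For $p<2$, almost everywhere convergence fails at every order below $1/p-1/2$. The upper bounds combine identities for Bessel functions of varying order with the recent Euclidean local smoothing and square function theorems.
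\end{abstract}

\maketitle

\section{Introduction and main results}

For $\nu\ge1/2$, let $s_{\nu,1}<s_{\nu,2}<\cdots$ be the positive zeros of the Bessel function $J_\nu$. The functions
\[
\phi_{\nu,k}(r)=c_{\nu,k}\sqrt r\,J_\nu(s_{\nu,k}r),\qquad c_{\nu,k}=\frac{\sqrt2}{|J_{\nu+1}(s_{\nu,k})|},\qquad k\ge1,
\]
form an orthonormal basis of $L^2(0,1)$. Let $B$ be the unit ball of $\R^n$, $n\ge3$, and $S$ its boundary. As $Y$ runs over an orthonormal basis of spherical harmonics, the products
\[
r^{-(n-1)/2}\phi_{\nu,k}(r)Y(\omega),\qquad \nu=\deg Y+n/2-1,
\]
give an orthonormal basis of $L^2(B)$. They are the eigenfunctions of the Dirichlet Laplacian $P^2=-\Delta$, with eigenvalues $s_{\nu,k}^2$. The Bochner-Riesz means of order $\delta>0$ of this multidimensional Fourier-Bessel expansion, and their maximal operator, are
\[
\B_R^\delta f=(1-P^2/R^2)_+^\delta f,\qquad \B^\delta f=\sup_{R>0}|\B_R^\delta f|.
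\]
We write $\kappa=|1/p-1/2|$. The \emph{critical index} is the infimum of the orders $\delta$ for which $\B_R^\delta$ is bounded on $L^p(B)$ uniformly in $R$.

Ciaurri and Roncal \cite{CR} settled the questions of maximal boundedness and almost everywhere convergence for radial functions. In both the threshold is $\max\{0,n\kappa-1/2\}$. This is also the critical index for Fourier integrals, by Carleson and Sj\"olin \cite{CS} in the plane and by the recent manuscript \cite{OA} in all dimensions. For general functions in the ball, Balodis and C\'ordoba \cite{BC} obtained convergence in mixed norms, with exponent $2$ in the angular variable. In $L^p(B)$, the known sharp results come from estimates for spectral clusters on manifolds with boundary; see Sogge \cite{So}, Smith and Sogge \cite{SS}, and the recent \cite{Q1,Q2}. For $p>2$, whispering gallery modes confine that method to $p\ge(6n+4)/(3n-4)$. On general closed manifolds, Zhang \cite{Zh} has shown that the Euclidean index fails for every $2<p<2(n+1)/(n-1)$.

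We shall see that the ball has an index of its own, which exceeds the Euclidean one near $p=2$. Define
\[
\alpha(p)=\max\Big\{\frac\kappa2,\ n\kappa-\frac12\Big\},\qquad
\bar\alpha(p)=\max\Big\{\alpha(p),\ \frac{(n+1)\kappa}2-\frac14\Big\}.
\]
These numbers are equal unless $\frac1{2n}<\kappa<\frac1{2n-2}$, and they never differ by more than $1/(8n-4)$. The ends of the exceptional interval correspond to
\[
q_0=\frac{2n}{n-1},\qquad q_1=\frac{2(n-1)}{n-2}.
\]

\begin{Theo}\label{th:norm}
Let $n\ge3$ and $1\le p\le\infty$. The means $\B_R^\delta$ are uniformly bounded on $L^p(B)$ if $\delta>\bar\alpha(p)$, and they are not if $0<\delta<\alpha(p)$. In particular, the critical index is
\[
\frac\kappa2\quad\text{for }\kappa\le\frac1{2n},\qquad\qquad n\kappa-\frac12\quad\text{for }\kappa\ge\frac1{2n-2}.
\]
\end{Theo}

\begin{Theo}\label{th:max}
Let $n\ge3$, $2\le p\le\infty$ and $\delta>\bar\alpha(p)$. Then $\|\B^\delta f\|_p\le C\|f\|_p$.
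\end{Theo}

By Theorem \ref{th:norm}, this index is sharp for $p\notin(q_0,q_1)$. For $p<2$, pointwise convergence meets an obstruction twice as large as $\kappa/2$.

\begin{Theo}\label{th:div}
Let $n\ge3$, $1<p<2$ and $0<\delta<1/p-1/2$. There is $f\in L^p(B)$ such that $\limsup_{R\to\infty}|\B_R^\delta f|=\infty$ on a set of positive measure.
\end{Theo}

In contrast, every positive order gives almost everywhere convergence for radial functions when $p\ge2n/(n+1)$, by \cite{CR}. Tao's conjecture \cite{Ta} predicts the same for all functions on $\R^n$ when $p\ge(2n-1)/n$.

We do not determine the index inside the exceptional interval. We also leave open the endpoint $\delta=\kappa/2$ and the sharpness of Theorem \ref{th:div}.

The upper bounds use two Euclidean theorems from 2026. The first is the local smoothing theorem \cite[Theorem 1.1]{OA}: for $m\ge2$, $2\le p\le2m/(m-1)$ and $\eps>0$,
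\begin{equation}\label{LS}
\|e^{it\sqrt{-\Delta}}g\|_{L^p(\R^m\times[1,2])}\le C_\eps\|g\|_{W^{\eps,p}(\R^m)}.
\end{equation}
The second is Temur's square function estimate for the cone \cite{Te}. Suppose that $F$ is a function on $\R^{n+1}$ with Fourier transform supported where $|\xi|\simeq1$ and $|\tau-|\xi||\le\gamma$. Let $F_\theta$ be its pieces for a smooth partition of unity in $\xi/|\xi|$ adapted to caps of radius $\gamma^{1/2}$. Then
\begin{equation}\label{SF}
\|F\|_{q_0}\le C_\eps\gamma^{-\eps}\Big\|\Big(\sum_\theta|F_\theta|^2\Big)^{1/2}\Big\|_{q_0}.
\end{equation}
The negative results use neither theorem.

Theorem \ref{th:max} will follow from a square function inequality. Let $\lambda\ge1$ be a power of two, and let $(m_w)$ be a family of functions supported in $[\lambda,4\lambda]$. We consider two kinds of families.
\begin{itemize}
\item The family is \emph{sharp}, of width $W=1$, if the $m_w$ are characteristic functions of disjoint intervals, each contained in some $[a,a+1)$ with $a$ an integer.
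\item The family is \emph{smooth}, of width $W\in[1,\lambda]$, if the $m_w$ are supported in disjoint intervals of length $W$ and $|m_w^{(j)}|\le C_jW^{-j}$ for all $j\ge0$.
\end{itemize}
In both cases we put $Gf=(\sum_w|m_w(P)f|^2)^{1/2}$.

\begin{Theo}\label{th:sq}
For sharp or smooth families, $2\le p\le\infty$ and $\eps>0$,
\[
\|Gf\|_p\le C_\eps(\lambda/W)^{\bar\alpha(p)+\eps}\|f\|_p.
\]
\end{Theo}

The main step is an estimate in the mixed norm
\[
\|f\|_{p,2}=\Big\|\Big(\int_0^1|f(r\omega)|^2r^{n-1}\,dr\Big)^{1/2}\Big\|_{L^p(S)}.
\]
Here, unlike in \cite{BC}, the exponent $2$ is in the radial variable. In this norm the reflections at the boundary cost no power of $\lambda$. Put $\varrho=r+1/\lambda$.

\begin{Theo}\label{th:mixed}
Let $2\le p\le q_1$ and $\eps,\eps_0>0$. Suppose either that the family is sharp, or that it is smooth with $W\ge\lambda^{\eps_0}$ and $f$ is supported in $\{r\ge1/2\}$. Then
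\[
\|\varrho^{-1/2}Gf\|_{p,2}\le C_{\eps,\eps_0}\lambda^\eps\|\varrho^{-1/2}f\|_{p,2}.
\]
\end{Theo}

Section \ref{s:max} deduces Theorem \ref{th:max} from Theorem \ref{th:sq}. Theorems \ref{th:mixed} and \ref{th:sq} are proved in Sections \ref{s:mixed} and \ref{s:sq}. Section \ref{s:neg} contains the counterexamples. A lemma about the boundary layer is postponed to Section \ref{s:layer}.

We write $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ when this holds in both directions. We write $X\lessapprox Y$ if $X\le C_\eps\lambda^\eps Y$ for every $\eps>0$. A term is \emph{negligible} if it is $O(\lambda^{-K})$ times the $L^2$ norm of the data, for every $K$. We put $k_t(x)=t^{-m}(1+|x|/t)^{-K}$ on $\R^m$, with $K$ as large as needed. Functions on $B$ are extended by zero unless we say otherwise. In Theorems \ref{th:sq} and \ref{th:mixed} we may assume that $\lambda$ is large.

\section{Proof of Theorem \ref{th:max}}\label{s:max}

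We recall two standard facts. First, let $m$ be even and supported in $[-C\lambda,C\lambda]$, with $|m^{(j)}|\le C_jW^{-j}$ for some $0<W\le\lambda$. Finite propagation speed and the Gaussian bound for the heat kernel give
\begin{equation}\label{ker}
|m(P)(x,y)|\le C_K\lambda^n(1+W|x-y|)^{-K}.
\end{equation}
In particular, a Hilbert space valued function $u$ with $P$-spectrum in $[0,8\lambda]$ satisfies
\begin{equation}\label{const}
|u|^2\lesssim k_{1/\lambda}*|u|^2.
\end{equation}
Second, if the $\eta_j$ are bump functions adapted to balls of radius $1/t$ in $\R^m$ with bounded overlap, then Bessel's inequality gives
\begin{equation}\label{bumps}
\sum_j|\eta_j(D)g|^2\lesssim k_t*|g|^2 .
\end{equation}

The passage from square functions to maximal operators is classical; compare \cite{Ca}. Write
\[
(1-y^2)_+^\delta=h_1(y)+\sum_{j\ge2}2^{-j\delta}h_j(y),
\]
where $h_1\in C_c^\infty$ is even and $h_j$ is a bump function adapted to $2^{-j-1}\le1-|y|\le2^{1-j}$. By \eqref{ker}, $\sup_R|h_1(P/R)f|$ is dominated by the Hardy-Littlewood maximal function. Since $\B_R^\delta=0$ for $R\le2$, we only consider $R\in[2\lambda,4\lambda]$ with $\lambda\ge1$ dyadic.

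Take $\chi\in C_c^\infty(1/2,8)$ equal to $1$ on $[1,4]$, and put $f_\lambda=\chi(P/\lambda)f$. Interpolation between $p=2$ and $p=\infty$ shows that the $\ell^p$ norm of $(\|f_\lambda\|_p)_\lambda$ is $O(\|f\|_p)$.

If $W=2^{-j}\lambda\ge1$, then
\[
\sup_{2\lambda\le R\le4\lambda}|h_j(P/R)f|^2\lesssim\int_{2\lambda}^{4\lambda}\big(|h_j(P/R)f_\lambda|^2+|W\partial_Rh_j(P/R)f_\lambda|^2\big)\frac{dR}W.
\]
The right side is, up to a constant, an average of functions $(Gf_\lambda)^2$ for smooth families of width comparable to $W$. We apply Theorem \ref{th:sq} and take the $\ell^p$ norm in $\lambda$. These terms contribute $O(\sum_j2^{j(\bar\alpha(p)+\eps-\delta)}\|f\|_p)$.

The terms with $2^j>\lambda$ add up to a multiplier supported in $[R-4,R]\cap[\lambda,4\lambda]$, of total variation $O(\lambda^{-\delta})$. Their contribution is at most $C\lambda^{-\delta}\sup_I|\one_I(P)f|$, where $I$ runs over the subintervals of the sets $[a,a+1)\cap[\lambda,4\lambda]$. Each of these sets contains $O(\lambda)$ distinct numbers $s_{\nu,k}$. By the Rademacher-Menshov binary splitting, the supremum is bounded by a sum of $O(\log2\lambda)$ functions $Gf$ for sharp families. Theorem \ref{th:sq} gives $O(\lambda^{\bar\alpha(p)+2\eps-\delta}\|f\|_p)$, which is summable in $\lambda$ for small $\eps$. \qed

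\section{Fourier-Bessel expansions of varying order. Proof of Theorem \ref{th:mixed}}\label{s:mixed}

After multiplication by $r^{(n-1)/2}$, the operator $P^2$ acts on harmonics of degree $\nu-n/2+1$ as
\[
L_\nu=-\partial_r^2+(\nu^2-1/4)r^{-2}
\]
on $L^2(0,1)$, with eigenfunctions $\phi_{\nu,k}$. We shall fix the direction $\omega$ and estimate the sum over $\nu$.

Splitting $f$ into its even and odd parts, we may suppose that $\nu\in\V=\nu_0+2\mathbb Z$, where $\nu_0$ is $n/2-1$ or $n/2$. For dyadic $N$ put $\V_N=\V\cap[N,2N)$. For a sequence $(x_\nu)_{\nu\in\V}$ in a Hilbert space and $\gamma>0$, define
\[
\hat x(t)=\sum_\nu e^{i\nu t}x_\nu,\qquad
\|x\|_{\pm,\gamma}^2=\int_{-\pi/2}^{\pi/2}\|\hat x(t)\|^2(|t|+\gamma)^{\pm1}\,dt .
\]
The two norms are dual to each other up to a constant, and $\sum\|x_\nu\|^2\lesssim\|x\|_{-,1/\lambda}^2$. Below, $(x_\nu)$ is a finitely supported sequence in $L^2(0,1)$ that vanishes for $\nu<\nu_0$.

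\subsection{Technical lemmas}
Put $\Phi_\mu(y)=\sqrt yJ_\mu(y)$ for $\mu>0$. The Hankel transform, with kernel $\Phi_\mu(sr)$, is unitary on $L^2(0,\infty)$. We also use the recurrences
\begin{equation}\label{rec}
\Phi_\mu(y)+\Phi_{\mu+2}(y)=\frac{2(\mu+1)}y\Phi_{\mu+1}(y),\qquad 2J_\mu'=J_{\mu-1}-J_{\mu+1},
\end{equation}
and the orthogonality underlying Neumann series \cite[\S13.41]{Wa}:
\begin{equation}\label{neu}
\int_0^\infty\Phi_\mu(sr)\Phi_{\mu'}(sr)\frac{dr}{r^2}=\frac s{2\mu}\,\delta_{\mu,\mu'},\qquad \mu-\mu'\in2\mathbb Z.
\end{equation}

For $\nu\ge1/2$, the zeros of $J_\nu$ are at least $\pi$ apart, and $s_{\nu,k}^2\ge\nu^2+1$. Let $M_\nu=J_\nu^2+Y_\nu^2$. The Wronskian identity and \cite[\S13.74]{Wa} give
\begin{equation}\label{norm}
c_{\nu,k}^2=\frac{\pi^2}2s^2M_\nu(s)\le\frac{\pi s^2}{\sqrt{s^2-\nu^2}},\qquad s=s_{\nu,k}.
\end{equation}
By Nicholson's formula \cite[\S13.73]{Wa}, $M_\nu(s)$ increases with $\nu$ and decreases with $s$.

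\begin{Lem}\label{l:zeros}
If $\nu\ge1/2$ and $s=s_{\nu,k}\ge2(\nu+2)$, then $k\ge2$ and
\[
0<s_{\nu,k}-s_{\nu+2,k-1}\le4(\nu+1)/s.
\]
\end{Lem}
\begin{proof}
We have $k\ge2$ because $s_{\nu,1}^2<2(\nu+1)(\nu+3)$; see \cite[\S15.3]{Wa}. By interlacing \cite[\S15.22]{Wa}, $s'=s_{\nu+2,k-1}$ is the last zero of $\Phi=\Phi_{\nu+2}$ before $s$. Since $J_\nu(s)=0$, the recurrences give
\[
\frac{\Phi'(s)}{\Phi(s)}=\frac s{2(\nu+1)}-\frac{\nu+3/2}s\ge\frac s{4(\nu+1)}.
\]
By Bessel's equation, $|\Phi|$ is concave on $[s',s]$. Hence $s-s'\le\Phi(s)/\Phi'(s)$.
\end{proof}

\begin{Lem}\label{l:gram}
Let $I\subset[\lambda,4\lambda]$ have length at most $1$, and let $N\ge4$. If each $y_\nu$ lies in the range of $\one_I(\sqrt{L_\nu})$, then
\[
\Big\|r^{-1}\sum_{\nu\in\V_N}y_\nu\Big\|^2\lessapprox\frac\lambda N\sum_{\nu\in\V_N}\|y_\nu\|^2 .
\]
\end{Lem}
\begin{proof}
For each $\nu$ there is at most one zero $s_\nu\in I$, and then $\nu\le4\lambda$. Let $\phi_\nu$ be the corresponding eigenfunction. Green's formula gives
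\[
(\nu^2-\mu^2)\langle r^{-2}\phi_\nu,\phi_\mu\rangle=(s_\nu^2-s_\mu^2)\langle\phi_\nu,\phi_\mu\rangle .
\]
So the Gram matrix of the $\phi_\nu/r$ has off-diagonal entries $O(\lambda N^{-1}|\nu-\mu|^{-1})$. Its diagonal entries are $O(\lambda/N)$. This follows from \eqref{neu} and \eqref{norm} if $N\le\lambda/8$, and from $(\nu^2-1/4)\|\phi_\nu/r\|^2\le s_\nu^2$ otherwise. Schur's test finishes the proof.
\end{proof}

\subsection{Sharp families}

\begin{Lem}\label{l:sharp}
For a sharp family $(\one_I)$,
\[
\sum_I\Big\|\varrho^{-1/2}\sum_\nu\one_I(\sqrt{L_\nu})x_\nu\Big\|^2\lessapprox\|\varrho^{-1/2}x\|_{-,1/\lambda}^2 .
\]
\end{Lem}
\begin{proof}
For each $\nu$ we have $\sum_I\|\one_I(\sqrt{L_\nu})x_\nu\|^2\le\|x_\nu\|^2$. Together with Lemma \ref{l:gram}, this handles $\nu\ge\lambda/4$. It also handles $\nu<4$, where the $\phi_{\nu,k}$ are uniformly bounded. So we fix $4\le N\le\lambda/8$, sum only over $\V_N$, and put $\beta=N/\lambda$.

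We dualize against functions $g_I$. At a logarithmic cost we may assume that the $g_I$ are supported where $\varrho\simeq\rho$, and the $x_\nu$ where $\varrho\simeq\rho'$. With $A_I=\rho\|g_I\|^2$, we must prove
\begin{equation}\label{goal}
\Big|\sum_I\sum_{\nu\in\V_N}\int g_I\,\one_I(\sqrt{L_\nu})x_\nu\,dr\Big|^2\lessapprox\frac1{\rho'}\|x\|_{-,1/\lambda}^2\sum_IA_I .
\end{equation}

\emph{Step 1: removing the zeros from the kernel.} For $\sigma\in[a,a+1)$ and smooth $H$,
\[
H(\sigma)=\int_a^{a+1}\big(H(s)+(s-a-\one_{\{s>\sigma\}})H'(s)\big)\,ds .
\]
Apply this with $H(s)=J_\nu(sr)J_\nu(sr')$ and $\sigma=s_{\nu,k}$, and use \eqref{rec}. For $I\subset[a,a+1)$, the kernel of $\one_I(\sqrt{L_\nu})$ becomes a sum of five terms of the form
\[
r^{|e|}r'^{|e'|}\int_a^{a+1}b_{I,s}(\nu)\,\Phi_{\nu+e}(sr)\Phi_{\nu+e'}(sr')\,ds,\qquad e,e'\in\{0,\pm1\}.
\]
Here $b_{I,s}(\nu)=0$ unless some $s_{\nu,k}$ lies in $I$. In that case it equals $c_{\nu,k}^2/s$ times either $1$ or $\pm\frac12(s-a-\one_{\{s>s_{\nu,k}\}})$. We set $b_{I,s}=0$ outside $\V_N$. We treat one of the five terms, absorbing the factors $r$ and $r'$ into $g_I$ and $x_\nu$.

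We claim that \emph{$b_{I,s}$ is bounded and has variation $O(1)$ on every interval of length $1/\beta$.} Call a set of pairs $(\nu,k)$ with $\nu+2k$ constant a \emph{branch}. Let $\nu_1$ be the first element of $\V_N$ in the given interval. Start at a pair with $\nu\in\V_N$ in that interval and $s_{\nu,k}\in I$, and follow its branch down to the order $\nu_1$. By Lemma \ref{l:zeros} the zero increases by $O(\beta)$ at each step, so we arrive at a zero of $J_{\nu_1}$ in $[a,a+C]$. Hence only $O(1)$ branches contribute. On each of them $s_{\nu,k}$ decreases with $\nu$, and so $M_\nu(s_{\nu,k})$ increases. By \eqref{norm}, the contribution of a branch is a product of bounded monotone sequences, restricted to an interval. This proves the claim.

Choose signs with $\epsilon_{\nu+2}=-\epsilon_\nu$, and put
\[
T_\nu x(s)=\epsilon_\nu\int x(r)\Phi_{\nu+e'}(sr)\,dr,\qquad
a_{I,s}(\nu)=\epsilon_\nu\int g_I(r)\Phi_{\nu+e}(sr)\,dr .
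\]
The sum to be estimated in \eqref{goal} is now
\begin{equation}\label{pair}
\int_\lambda^{4\lambda+1}\sum_\nu(T_\nu x_\nu)(s)\,z_s(\nu)\,ds,\qquad
z_s=\sum_{I\subset[\lfloor s\rfloor,\lfloor s\rfloor+1)}b_{I,s}\,a_{I,s}.
\end{equation}

\emph{Step 2: the first factor.} View $T_\nu$ as an operator from $L^2(\{\varrho\simeq\rho'\})$ to $L^2(\lambda,4\lambda+1)$. Extend the sequence $(T_\nu)$ by constants on both sides of $\V_N$. Unitarity and \eqref{rec} give $\|T_\nu\|\le1$ and $\|T_{\nu+2}-T_\nu\|\lesssim\beta/\rho'$. (The second bound is trivial when $\rho'\simeq1/\lambda$.)

It follows that $(y_\nu)\mapsto(T_\nu^*y_\nu)$ is bounded for the norms $(\int\|\hat y\|^2(|t|+\beta/\rho')^j\,dt)^{1/2}$ with $j=0$ and $j=2$. By interpolation it is bounded for $j=1$. Dualizing, we get
\begin{equation}\label{first}
\|(T_\nu x_\nu)\|_{-,\beta}^2\lesssim\frac1{\rho'}\|(T_\nu x_\nu)\|_{-,\beta/\rho'}^2\lesssim\frac1{\rho'}\|x\|_{-,1/\lambda}^2 .
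\end{equation}

\emph{Step 3: the second factor.} Fix $I$ and $s$, and write $a,b,A$ for $a_{I,s},b_{I,s},A_I$. Bessel's inequality for the system \eqref{neu}, together with \eqref{rec}, gives
\begin{equation}\label{two}
\sum_{\nu\ge N}\nu|a(\nu)|^2\lesssim\lambda\rho A,\qquad
\sum_{\nu\ge N}\frac{|a(\nu+2)-a(\nu)|^2}\nu\lesssim\frac A{\lambda\rho}.
\end{equation}
By Cauchy-Schwarz, the total variation of $|a|^2$ on $\nu\ge N$ is $O(A)$. Since $a$ tends to zero, its supremum there is $O(A^{1/2})$.

Divide $\V_N$ into blocks of length $1/\beta$, with at most one shorter block. On a full block, the maximum of $|a|^2$ is at most its mean plus its variation. Hence
\begin{equation}\label{blocks}
\sum_{\text{blocks}}\max|a|^2\lesssim A .
\end{equation}

Let $y=ba$. Then $\sum|y(\nu)|^2\lesssim A/\beta$, and we claim that
\begin{equation}\label{besov}
\sum_\nu|y(\nu+2j)-y(\nu)|^2\lesssim jA,\qquad1\le j\le1/\beta .
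\end{equation}
When the difference falls on $b$, this follows from \eqref{blocks} and the claim in Step 1. The difference need only fall on $a$ when both $\nu$ and $\nu+2j$ are in $\V_N$. By \eqref{two}, those terms contribute at most $C\min\{\rho A/\beta,\,j^2\beta A/\rho\}\le CjA$.

For fixed $s$ and $\nu$, at most one term of $z_s(\nu)$ is nonzero. So $z_s$ satisfies the same two bounds as $y$, with $A$ replaced by the sum $A(s)$ of the $A_I$ over $I\subset[\lfloor s\rfloor,\lfloor s\rfloor+1)$. Use \eqref{besov} on the ranges $\pi/4\le j|t|\le\pi/2$, with $j$ dyadic, and the $\ell^2$ bound for $|t|\le\beta$. Parseval's identity gives $\|z_s\|_{+,\beta}^2\lessapprox A(s)$. Since $\int A(s)\,ds=\sum_IA_I$, the estimate \eqref{goal} follows from \eqref{pair} and \eqref{first}.
\end{proof}

\subsection{Smooth families}

\begin{Lem}\label{l:smooth}
Let the family be smooth, with $W\ge\lambda^{\eps_0}$, and let the $x_\nu$ be supported in $[1/2,1]$. Then
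\[
\sum_w\Big\|\sum_\nu m_w(\sqrt{L_\nu})x_\nu\Big\|^2\lessapprox\|x\|_{-,1/\lambda}^2 .
\]
\end{Lem}
\begin{proof}
For real $\nu$, let $\tilde L_\nu=-\partial_r^2+(\nu^2-1/4)\max\{r,1/4\}^{-2}$ with Dirichlet conditions. Put $F_w(E)=m_w(\sqrt{E_+})$. For data in $[1/2,1]$, the wave equations of $L_\nu$ and $\tilde L_\nu$ have the same solutions up to time $1/4$. On such data, therefore, $F_w(L_\nu)-F_w(\tilde L_\nu)$ is negligible for $\nu\ge1/2$.

Let $N_0\simeq(W\lambda)^{1/2}$ be dyadic. We have $\int|\sigma|^j|\hat F_w(\sigma)|\,d\sigma\lesssim N_0^{-2j}$. By Duhamel's formula, the $j$th derivative of $e^{i\sigma\tilde L_\nu}$ with respect to $\nu^2$ has norm at most $(16|\sigma|)^j$. Thus
\[
\|\partial_\nu^jF_w(\tilde L_\nu)\|\lesssim\big((|\nu|+N_0)/N_0^2\big)^j .
\]

Take a smooth dyadic partition $(\chi_N)$ in $\nu$, with $N_0\le N\lesssim\lambda$. Here $\chi_{N_0}$ is supported in $|\nu|\le2N_0$, and the other $\chi_N$ in $[N/2,2N]$. We have
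\[
\sum_\nu\chi_N(\nu)F_w(\tilde L_\nu)x_\nu=\frac1\pi\int_{-\pi/2}^{\pi/2}\Big(\sum_{\nu\in\V}e^{-i\nu t}\chi_N(\nu)F_w(\tilde L_\nu)\Big)\hat x(t)\,dt .
\]
By summation by parts, the operator in brackets is negligible for $|t|\ge t_N=\lambda^\eps N/N_0^2$. So we may replace $x$ by the sequence $y$ with $\hat y=\one_{\{|t|\le t_N\}}\hat x$. We then have, up to negligible terms,
\[
\sum_w\Big\|\sum_\nu\chi_N(\nu)F_w(\tilde L_\nu)y_\nu\Big\|^2\lessapprox\frac{N_0^2}N\sum_\nu\|y_\nu\|^2 .
\]
For $N=N_0$ this is Cauchy-Schwarz in $\nu$. For $N>N_0$ we return to $L_\nu$, cut the support of each $m_w$ into $O(W)$ unit intervals, and apply Cauchy-Schwarz and Lemma \ref{l:gram}. Since $t_N\gtrsim1/\lambda$, the right side is $O(\lambda^\eps\|x\|_{-,1/\lambda}^2)$.
\end{proof}

\subsection{The angular variable}
Let $\mathcal A=(-\Delta_S+(n/2-1)^2)^{1/2}$, which multiplies harmonics of degree $\nu-n/2+1$ by $\nu$. The next lemma carries \eqref{LS} to the sphere by Penrose's conformal map. Zhang \cite[Appendix A]{Zh} also derives estimates on the sphere from \eqref{LS}.

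\begin{Lem}\label{l:sphere}
Let $2\le p\le q_1$ and $0<\tau\le\pi/2$. If $F$ is a Hilbert space valued spherical polynomial of degree $O(\lambda)$, then
\[
\|e^{it\mathcal A}F\|_{L^p(S\times[-\tau,\tau])}\lessapprox\tau^{1/p}\|F\|_{L^p(S)} .
\]
\end{Lem}
\begin{proof}
By the Marcinkiewicz-Zygmund theorem we may take $F$ scalar. Rescale \eqref{LS}, with $m=n-1$, and sum over dyadic time intervals. This shows that solutions of the wave equation on $\R^{n-1}$ with Cauchy data $(V_0,V_1)$ satisfy
\[
\|V\|_{L^p(\R^{n-1}\times[-2\tau,2\tau])}\lesssim\tau^{1/p}(\|V_0\|_{W^{\eps,p}}+\|V_1\|_{W^{\eps-1,p}}).
\]
Write $\omega=(\cos\theta,\vartheta\sin\theta)$ and $\Theta=\cos t+\cos\theta$. The formula
\[
V\Big(\frac{\vartheta\sin\theta}\Theta,\frac{\sin t}\Theta\Big)=\Theta^{n/2-1}\,e^{it\mathcal A}F(\omega),\qquad|t|+\theta<\pi,
\]
defines such a solution. On the compact set $\theta\le\pi/8$, $|t|\le\pi/2$, the change of variables and the factor $\Theta$ are smooth and nondegenerate. There $V$ depends only on its data in a fixed ball. After a cutoff, the norm of the data is $O(\|F\|_{W^{\eps,p}(S)})=O(\lambda^\eps\|F\|_p)$. Finitely many such caps cover $S$.
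\end{proof}

\begin{proof}[Proof of Theorem \ref{th:mixed}]
Only harmonics of degree at most $4\lambda$ contribute to $Gf$, and smooth cutoffs in the degree are uniformly bounded on $L^p(S)$. So we may assume that $F(\omega)=r^{(n-1)/2}f(r\omega)$ is an $L^2(0,1)$-valued polynomial of degree $O(\lambda)$. Apply Lemma \ref{l:sharp} or Lemma \ref{l:smooth} to the harmonic components of $F$ at the point $\omega$. In the smooth case $Gf$ is negligible for $r\le1/4$, by \eqref{ker}, so the weight plays no role. Up to negligible terms, we obtain
\[
\int_0^1|Gf(r\omega)|^2\frac{r^{n-1}dr}\varrho\lessapprox\int_{-\pi/2}^{\pi/2}\|e^{it\mathcal A}(\varrho^{-1/2}F)(\omega)\|_{L^2(0,1)}^2\frac{dt}{|t|+1/\lambda}.
\]
Split the $t$ integral dyadically, and use H\"older's inequality and Lemma \ref{l:sphere}.
\end{proof}

\section{Proof of Theorem \ref{th:sq}}\label{s:sq}

Put $\Omega_d=\{x\in B:1-|x|\le d\}$. We need four lemmas. The first two pass from the mixed norm to $L^p$.

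\begin{Lem}\label{l:avg}
If $2\le p\le q_1$, $1/\lambda\le t\le1$ and $u$ is supported in $B$, then
\[
\|(k_t*|u|^2)^{1/2}\|_p\lesssim t^{-\kappa}\|\varrho^{-1/2}u\|_{p,2}.
\]
\end{Lem}
\begin{proof}
A ball $Q$ of radius $t$ centered at $y$ subtends a cap of measure $O((t/(|y|+t))^{n-1})$. H\"older's inequality on that cap gives
\[
t^n\Big(t^{-n}\int_Q|u|^2\Big)^{p/2}\lesssim t^{-p\kappa}\int_S\Big(\int_0^1\frac{|(\one_Qu)(r\omega)|^2}{(r+t)^{2(n-1)\kappa}}\,r^{n-1}dr\Big)^{p/2}d\omega .
\]
Sum over a cover with bounded overlap, and note that $2(n-1)\kappa\le1$.
\end{proof}

\begin{Lem}\label{l:shell}
Let $1\le U\le\lambda/100$ and $t=(\lambda U)^{-1/2}$. Let $v=(v_w)$, where the Fourier transform of $v_w$ is supported in $\{||\xi|-R_w|\le U\}$ and $R_w\in[\lambda,4\lambda]$. Then
\[
\|v\|_{L^{q_0}(\ell^2)}\lessapprox\|(k_t*|v|^2)^{1/2}\|_{q_0}.
\]
\end{Lem}
\begin{proof}
Rescale \eqref{SF} and apply it to $\psi(U\tau)\sum_w\pm v_w(x)e^{iR_w\tau}$, where $\hat\psi\in C_c^\infty$. Averaging over the signs bounds the left side by $\lambda^\eps\|(\sum_{w,\theta}|v_{w,\theta}|^2)^{1/2}\|_{q_0}$. On the spectrum of $v_w$, the angular cutoffs agree with bump functions on balls of radius $O(1/t)$ with bounded overlap. Now use \eqref{bumps}.
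\end{proof}

The third lemma says that energy from the interior does not accumulate at the boundary. It is proved in Section \ref{s:layer}.

\begin{Lem}\label{l:layer}
Let $1/\lambda\le d\le D\le1/2$, and let $f$ vanish on $\Omega_D$. For sharp or smooth families,
\[
\|Gf\|_{L^2(\Omega_d)}\lessapprox(d/D)^{1/2}\|f\|_2 .
\]
\end{Lem}

The fourth treats the scales at which the boundary is absent or nearly flat.

\begin{Lem}\label{l:flat}
Let $p\in\{q_0,q_1\}$, $\alpha(p)<\sigma<1$ and $N=s\lambda\ge1$. For $f$ with $P$-spectrum in $[\lambda/2,8\lambda]$, put $H_sf=(s^{-1}\int_0^s|\cos(\tau P)f|^2d\tau)^{1/2}$. Then, with $C_0=C_0(n)$,
\[
\|H_sf\|_{L^p(B\setminus\Omega_s)}\lesssim N^\sigma\|f\|_p,\qquad
\|H_sf\|_{L^p(B)}\lesssim(N^\sigma+N^{C_0}/\lambda)\|f\|_p .
\]
\end{Lem}
\begin{proof}
On $\R^n$, the operator $g\mapsto(\int_0^1|\cos(\tau\sqrt{-\Delta})g|^2d\tau)^{1/2}$ maps $W^{\sigma,p}$ to $L^p$. For $p=q_0$ this follows from \eqref{LS}. For $p=q_1$, interpolate with the $L^\infty$ bound $O(2^{j(n-1)/2})$ at frequency $2^j$, which comes from finite propagation and Plancherel's theorem. By scaling,
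\begin{equation}\label{euc}
\Big\|\Big(\frac1N\int_0^N|\cos(\tau\sqrt{-\Delta})g|^2d\tau\Big)^{1/2}\Big\|_p\lesssim N^\sigma\|g\|_{W^{1,p}} .
\end{equation}

Dilate space and time by $\lambda$. The domain now has radius $\lambda$, and the frequency is about $1$. Let $v=\cos(\tau P)f$ for $0\le\tau\le N$. By \eqref{ker} and elliptic regularity, $\|f\|_{W^{1,p}}\lesssim\|f\|_p$ and $\|v(\tau)\|_{W^{2,p}}\lesssim N^C\|f\|_p$. The first assertion follows from \eqref{euc} and finite propagation. For the second we may assume that $N\le c\lambda$, with $c$ small.

Cover the layer of thickness $N$ by balls $Q$ of radius $2N$, centered on the boundary and with bounded overlap. On $10Q$, flatten the boundary by a shear and extend $v$ as an odd function. It then solves the Euclidean wave equation with a source whose $L^2(10Q)$ norm is $O(N^C\lambda^{-1}\|v(\tau)\|_{W^{2,p}(20Q)})$. Hence $v=v_Q+e_Q$ on $Q$, where $v_Q$ is a free wave with localized data and, by the energy inequality,
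\[
\sum_Q\sup_{\tau\le N}\|e_Q(\tau)\|_{L^2(Q)}^p\lesssim(N^C\lambda^{-1})^p\|f\|_p^p .
\]
By \eqref{const}, $(H_sf)^2\lesssim k_1*(H_sf)^2$ in these units. So local $L^2$ bounds suffice for the errors $e_Q$, while \eqref{euc} applies to the $v_Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:sq}]
The case $p=2$ is trivial. For $p=\infty$, the cluster estimate of \cite{So} gives $\|Gf\|_\infty^2\lesssim W\lambda^{n-1}\|f\|_2^2$. This suffices for sharp families. For smooth ones, \eqref{ker} lets us first restrict $f$ to a ball of radius $(\lambda/W)^\eps/W$ about the point considered. The function $\bar\alpha$ is affine in $\kappa$ between the values corresponding to $2,q_0,q_1,\infty$. So it remains to treat $p\in\{q_0,q_1\}$. Note that $\alpha=\kappa/2$ at $q_0$ and $\alpha=\kappa$ at $q_1$.

Suppose first that the family is sharp and $s=1$, or that it is smooth with $W\ge\lambda^{2\eps}$ and $s=\lambda^\eps/W$. We claim that
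\begin{equation}\label{main}
\|Gf\|_{L^p(\Omega_s)}\lesssim\lambda^{C\eps}(\lambda s)^{\alpha(p)}\|f\|_p .
\end{equation}
By \eqref{ker} we may assume that $f$ is supported in $\Omega_{2s}$, and then Theorem \ref{th:mixed} applies. Since $\kappa\ge1/(2n)$, H\"older's inequality in $r$ gives
\begin{equation}\label{holder}
\|\varrho^{-1/2}\one_{\Omega_D}f\|_{p,2}\lessapprox D^\kappa\|f\|_p .
\end{equation}
For $p=q_1$, the claim follows from \eqref{const}, Lemma \ref{l:avg} with $t=1/\lambda$, Theorem \ref{th:mixed} and \eqref{holder}.

Now let $p=q_0$. We first show that
\begin{equation}\label{thin}
\|\varrho^{-1/2}\one_{\Omega_d}Gf\|_{p,2}\lessapprox d^\kappa\|f\|_p,\qquad d\ge1/\lambda .
\end{equation}
Theorem \ref{th:mixed} and \eqref{holder} cover the case $d\ge1/4$, and also the part of $f$ in $\Omega_{2d}$. The rest of $f$ is a sum of pieces $f_D$ supported in $\Omega_{2D}\setminus\Omega_D$, with $D\in[d,1/2]$ dyadic. Interpolate Lemma \ref{l:layer} with Theorem \ref{th:mixed} at $q_1$. The $L^2$ estimate has weight $1/n=2\kappa$, so
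\[
\|\varrho^{-1/2}\one_{\Omega_d}Gf_D\|_{p,2}\lessapprox(d/D)^\kappa\|\varrho^{-1/2}f_D\|_{p,2}\lessapprox d^\kappa\|f\|_p .
\]
This proves \eqref{thin}.

Consider a layer $\Omega_d\setminus\Omega_{d/2}$ with $\lambda^{2\eps-1}\le d\le s$. The formulas for the eigenfunctions extend $m_w(P)f$ to a function $u_w$ on $\R^n$, with Fourier transform supported in $\{|\xi|\in\operatorname{supp}m_w\}$. By \eqref{norm}, $\sum_w|u_w|^2\lesssim\lambda^C\|f\|_2^2$.

Put $U=\lambda^\eps/d\ge W$. Let $\psi$ be a Schwartz function with integral $1$ and compactly supported Fourier transform. Let $\chi$ be the convolution of $U^n\psi(U\cdot)$ with the characteristic function of the $d/8$-neighborhood of the layer. Up to negligible and rapidly decreasing errors, $\chi$ equals $1$ on the layer and $0$ outside $\Omega_{2d}$. Apply Lemma \ref{l:shell} to $(\chi u_w)$, then Lemma \ref{l:avg} and \eqref{thin}. This gives
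\[
\|Gf\|_{L^p(\Omega_d\setminus\Omega_{d/2})}\lesssim\lambda^{C\eps}(\lambda/d)^{\kappa/2}d^\kappa\|f\|_p\le\lambda^{C\eps}(\lambda s)^{\kappa/2}\|f\|_p .
\]
There remains a set $\Omega_d$ with $\lambda^{\eps-1}\le d\le\lambda^{2\eps-1}$. On it, \eqref{const}, Lemma \ref{l:avg} and \eqref{thin} give the bound $\lambda^\eps(\lambda d)^\kappa\|f\|_p\le\lambda^{C\eps}\|f\|_p$. This proves \eqref{main}, and with it the theorem for sharp families.

Finally, let the family be smooth, and take $f_\lambda$ as in Section \ref{s:max}. Applying \eqref{bumps} in the time variable, we get
\begin{equation}\label{time}
Gf\lesssim\sum_{j\ge0}2^{-jK}H_{2^j/W}f_\lambda .
\end{equation}
If $\lambda/W\le\lambda^{1/C_0}$, the result follows from Lemma \ref{l:flat}. Otherwise a loss $\lambda^{C\eps}$ is admissible, and there are two cases. If $W\ge\lambda^{2\eps}$, use \eqref{main} on $\Omega_s$. On its complement use \eqref{time} and Lemma \ref{l:flat}, the terms with $2^j>\lambda^\eps$ being negligible. If $W<\lambda^{2\eps}$, each $m_w$ is a bounded multiple of an average of characteristic functions of intervals. Each such interval meets $O(W)$ sets $[a,a+1)$, so the sharp case applies.
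\end{proof}

\section{Proofs of Theorem \ref{th:norm} and Theorem \ref{th:div}}\label{s:neg}

The sufficiency in Theorem \ref{th:norm} follows from Theorem \ref{th:max} and duality. The necessity of $\delta>n\kappa-1/2$ is already visible on radial functions \cite[Theorems 6 and 7]{CR}.

The other obstructions are instances of the compression phenomenon of Bourgain \cite{Bo} and of Minicozzi and Sogge \cite{MS}. Here rays lying in one hyperplane fill an open set after a single reflection. For Theorem \ref{th:div} we also let the frequency depend on the direction, as in Tao's example \cite{Ta}.

We test the means through resolvents. For fixed $A\ge1$ and $z=R+iA$ with $R$ large, put $\mathcal R_z=-2iz(P^2-z^2)^{-1}$. Then $\|\mathcal R_z\|_{2\to2}\le2/A$. The beta integral gives
\[
(P^2-z^2)^{-1}=(\delta+1)\int_0^\infty\frac{\tau^\delta}{(\tau-z^2)^{\delta+2}}\,\B^\delta_{\sqrt\tau}\,d\tau .
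\]
Hence, with constants depending on $A$,
\begin{equation}\label{res}
|\mathcal R_zf|\lesssim R^\delta\B^\delta f,\qquad
\|\mathcal R_z\|_{p\to p}\lesssim R^\delta\sup_{R'>0}\|\B^\delta_{R'}\|_{p\to p}.
\end{equation}

\subsection{The reflected rays}
Let $\Gamma=S\cap\{x_n=1/2\}$, and let $y_0\in\Gamma$ have first two coordinates $1/\sqrt2$ and $1/2$. For small $\theta$ put $\omega=\omega_\theta=(\cos\theta,\sin\theta,0,\dots,0)$. For $y\in S$ near $y_0$, let $O_y$ be the reflection in $y^\perp$, and put $\omega^*=O_y\omega$. We claim that the map
\begin{equation}\label{map}
(\theta,y,t)\mapsto y+t\omega^*,\qquad y\in\Gamma,
\end{equation}
has invertible differential at $(0,y_0,t)$ for $0<t<1/2$.

Suppose that $(d\theta,dy,dt)$ lies in the kernel. The vector $O_ye_n=e_n-y$ is orthogonal to $\omega^*$ and to $\Gamma$. Taking the scalar product with it gives $t\,\omega\cdot dy=0$. After applying $O_y$, the equation becomes
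\[
(1-2t\,\omega\cdot y)\,dy+t\,d\omega+\omega\,dt=0 .
\]
The scalar product with $\omega$ gives $dt=0$. The scalar product with $y$ then gives $d\theta=0$, because $e_2\cdot y_0\ne0$. So $dy=0$, which proves the claim.

Fix a small $t_0>0$. The map \eqref{map} is a diffeomorphism near the segment $\{0\}\times\{y_0\}\times[t_0,2t_0]$. On its image, $\theta$ is a smooth function of the point. Let $w=\lambda^{\eps-1/2}$ and
\[
b(y)=\eta(y)\eta_1\big((y_n-1/2)/w\big),\qquad y\in S.
\]
Here $\eta$ is a fixed bump function with small support about $y_0$, and $\eta_1$ is a bump function about $0$. The sheets
\[
\Sigma_\theta=\{y+t\omega^*: y\in\operatorname{supp}b,\ t_0\le t\le2t_0\}
\]
have measure comparable to $w$. They have bounded overlap when $\theta$ runs over a set of small angles separated by a fixed multiple of $w$.

\subsection{The reflected waves}
Near $y_0$ we use two systems of coordinates, $x=y+t\omega$ and $x=y+t\omega^*$, with $y\in S$. In each of them $y\cdot\omega+t$ solves the eikonal equation. Call these phases $\varphi_-=x\cdot\omega$ and $\varphi_+$. Let $a$ solve $2\partial_ta+a\Delta\varphi_+=0$, with $a=1$ on $S$.

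Let $\chi_-$ be smooth, equal to $0$ for $t\le-2t_0$ and to $1$ for $t\ge-t_0$. Let $\chi_+$ be smooth, equal to $1$ for $t\le3t_0$ and to $0$ for $t\ge4t_0$. With each term written in its own coordinates, set
\begin{gather*}
u_\theta=\chi_-(t)b(y)e^{iz\varphi_-}-\chi_+(t)b(y)a\,e^{iz\varphi_+},\\
f_\theta=\chi_-'(t)b(y)e^{iz\varphi_-},\qquad h_\theta=\chi_+'(t)b(y)a\,e^{iz\varphi_+}.
\end{gather*}
Then $u_\theta$ vanishes on $S$, and
\[
(P^2-z^2)u_\theta=-2iz(f_\theta-h_\theta)+O_{L^2}(w^{-3/2}).
\]
For $R\simeq\lambda$, it follows that $\mathcal R_zf_\theta=u_\theta+\mathcal R_zh_\theta+O_{L^2}(\lambda^{-2\eps}w^{1/2})$.

The first term of $u_\theta$ vanishes on $\Sigma_\theta$. Since $|e^{iz\varphi_+}|$ decreases with $t$, we have $\|h_\theta\|_2\le C\|u_\theta\|_{L^2(\Sigma_\theta)}$ with $C$ independent of $A$. We now fix $A$ large. For large $\lambda$,
\begin{equation}\label{close}
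\|\mathcal R_zf_\theta-u_\theta\|_2\le\tfrac13\|u_\theta\|_{L^2(\Sigma_\theta)}\simeq w^{1/2}.
\end{equation}
Since $u_\theta$ is bounded, \eqref{close} implies that $|\mathcal R_zf_\theta|\gtrsim1$ on a subset of $\Sigma_\theta$ of measure comparable to $w$. This remains true if we add to $\mathcal R_zf_\theta$ a function with $L^2$ norm $o(w^{1/2})$. All the $f_\theta$ are bounded and supported in the slab $|x_n-1/2|\lesssim w$.

From now on we use the angles with $\tan\theta_j=jw\in[c,2c]$, where $c>0$ is small and $j$ is an integer. We write $f_j$ for $f_{\theta_j}$.

\begin{proof}[End of the proof of Theorem \ref{th:norm}]
By duality we may take $p<2$. Let $z=\lambda+iA$ for every $j$. The function $(\sum_j|\mathcal R_zf_j|^2)^{1/2}$ is bounded below on a set of measure comparable to $1$. On the other hand,
\[
\Big\|\Big(\sum_j|f_j|^2\Big)^{1/2}\Big\|_p\lesssim w^{1/p-1/2}=w^\kappa .
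\]
By the Marcinkiewicz-Zygmund theorem, $\|\mathcal R_z\|_{p\to p}\gtrsim w^{-\kappa}$. In view of \eqref{res}, uniform boundedness forces $\delta\ge(1/2-\eps)\kappa$ for every small $\eps>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:div}]
This time we construct $f_j$ with $z_j=\lambda/\cos\theta_j+iA$. Then
\[
f_j(x)=\eta_1\big((x_n-1/2)/w\big)\,g(x,\theta_j)\,e^{i\lambda x_1}e^{i\lambda wjx_2},
\]
where $g$ is a fixed smooth function, compactly supported in $B$ in the variable $x$. Let $f=\sum_jf_j$. Summation by parts gives $|f|\lesssim\min\{w^{-1},|\sin(\lambda wx_2/2)|^{-1}\}$ on the slab. Hence $\|f\|_p\lesssim w^{2\kappa}$.

We have $\|(P^2-z_k^2)f_k\|_2\lesssim\lambda w^{1/2}$ and $|z_k^2-z_j^2|\gtrsim\lambda^2w|k-j|$. The identity
\[
(z_k^2-z_j^2)(P^2-z_j^2)^{-1}f_k=f_k-(P^2-z_j^2)^{-1}(P^2-z_k^2)f_k
\]
therefore shows that
\[
\|\mathcal R_{z_j}(f-f_j)\|_2\lesssim\frac{\log\lambda}{\lambda w}\,w^{1/2}=o(w^{1/2}).
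\]
By \eqref{res} and the remark after \eqref{close}, $\B^\delta(\lambda^\delta f)\gtrsim1$ on a set of measure comparable to $1$. If $\delta<\kappa$ and $\eps$ is small, then $\|\lambda^\delta f\|_p\to0$ as $\lambda\to\infty$. So $\B^\delta$ is not continuous in measure at the origin of $L^p(B)$. By Banach's principle, some function in $L^p(B)$ has an infinite maximal function on a set of positive measure. Its means are bounded on bounded ranges of $R$, so the theorem follows.
\end{proof}

\section{Proof of Lemma \ref{l:layer}}\label{s:layer}

Put $b=\lambda^{-\eps}D$. We may assume that $d\le b/4$, since otherwise the trivial $L^2$ bound suffices. By orthogonality we may work with a single $L=L_\nu$ and a function $x$ supported in $(0,1-D]$. Write $\|\cdot\|_{(d)}$ for the norm of $L^2(1-d,1)$. We first prove that, for $\zeta=E+i\eta$ with $\eta\ne0$ and $u=(L-\zeta)^{-1}x$,
\begin{equation}\label{ode}
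\|u\|_{(d)}\lesssim(d/b)^{1/2}\|u\|+\lambda^{-K}|\eta|^{-1}\|x\| .
\end{equation}

Use the variable $\sigma=1-r$. Put $\mu=\nu^2-1/4\ge0$, $Q(\sigma)=E-\mu(1-\sigma)^{-2}$ and $Q_0=Q(0)$. Then $Q$ is nonincreasing, and $2\mu\le-Q'\le16\mu$ on $[0,1/2]$. On $[0,D]$ we have $u''=-(Q+i\eta)u$, and $u(0)=0$. Caccioppoli's inequality gives
\begin{equation}\label{cacc}
\int_0^{b/2}|u'|^2\lesssim\max\{Q_0,b^{-2}\}\|u\|^2 .
\end{equation}

\emph{Case 1: $Q_0\le b^{-2}$.} By \eqref{cacc} and $u(0)=0$, we have $|u|^2\lesssim b^{-1}\|u\|^2$ on $[0,d]$. This gives \eqref{ode}.

\emph{Case 2: $Q_0>b^{-2}$ and $Q_0\ge32\mu b$.} Then $Q\ge Q_0/2$ on $[0,b]$. Since $(\Im u\bar u')'=\eta|u|^2$, the product $\eta\Im u\bar u'$ is nonnegative. So the energy $\mathcal E=|u'|^2+Q|u|^2$ satisfies
\[
\mathcal E'=Q'|u|^2+2\eta\Im u\bar u'\ge-\mathcal E/b
\]
on $[0,b]$. Its values on $[0,d]$ are thus controlled by its mean over $[b/4,b/2]$. By \eqref{cacc}, we again have $|u|^2\lesssim b^{-1}\|u\|^2$ on $[0,d]$.

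\emph{Case 3: $b^{-2}<Q_0<32\mu b$.} Now $\mu D^3\ge\lambda^{3\eps}/32$, and $Q\le-\mu D/2$ for $\sigma\ge D/2$. Let $g$ be supported in $\{\sigma\le d\}$, with $\|g\|=1$, and put $v=(L-\bar\zeta)^{-1}g$. The function $y=|v|^2$ satisfies $y''\ge\mu Dy$ on $(D/2,1)$ and vanishes at $\sigma=1$. By the maximum principle,
\[
y(\sigma)\le e^{-\sqrt{\mu D^3}/2}\,y(\sigma-D/2),\qquad\sigma\ge D .
\]
Since $\|v\|\le1/|\eta|$, we get $|\langle u,g\rangle|=|\langle x,v\rangle|\lesssim\lambda^{-K}|\eta|^{-1}\|x\|$. This completes the proof of \eqref{ode}.

For a sharp family, take $E=s_{\nu,k}^2$ in \eqref{ode}, multiply by $|\eta|$, and let $\eta\to0$. The projection $\Pi$ onto $\phi_{\nu,k}$ then satisfies
\[
\|\Pi x\|_{(d)}\lesssim(d/b)^{1/2}\|\Pi x\|+\lambda^{-K}\|x\|.
\]
Each interval of the family contains at most one zero of $J_\nu$, so the lemma follows by summing squares.

For a smooth family, let $F_w(E)=m_w(\sqrt{E_+})$. Take $E_w\in\operatorname{supp}F_w$, and put $\zeta_w=E_w+iW\lambda$. The Helffer-Sj\"ostrand formula \cite[\S2.2]{Da} expresses $F_w(L)$ as an integral of $(L-\zeta)^{-1}$ over $|\zeta-E_w|\lesssim W\lambda$, against a density that is $O(|\eta|(W\lambda)^{-2})$. On that region,
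\[
\|(L-\zeta)^{-1}x\|\lesssim W\lambda|\eta|^{-1}\|(L-\zeta_w)^{-1}x\|.
\]
Hence \eqref{ode} gives
\[
\|F_w(L)x\|_{(d)}\lesssim(d/b)^{1/2}\,W\lambda\,\|(L-\zeta_w)^{-1}x\|+\lambda^{-K}\|x\| .
\]
Finally, $\sum_w(W\lambda)^2|E-\zeta_w|^{-2}\lesssim1$ for every real $E$. The lemma follows from the spectral theorem. \qed

\end{document}
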